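\documentclass[12pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newcommand{\vep}{\varepsilon}
\newcommand{\prsum}{\mathop{{\sum}'}}
\newcommand{\ochi}{\overline{\chi}}
\newcommand{\rad}{\operatorname{rad}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\begin{flushleft}
MSC 11L20, 11L40
\end{flushleft}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\bfseries On character sums over shifted primes to an arbitrary modulus}
\end{center}

\vspace{0.5cm}

\textbf{Abstract.} Let $\chi$ be a primitive character to an arbitrary modulus $q$ and let $(a,q)=1$. We estimate the sum
\[
T(x)\,=\,\sum_{n\le x}\Lambda(n)\chi(n+a)
\]
with a power saving for $q^{1/2+\vep}\le x\le q^{2}$. A.A.~Karatsuba reached the exponent $1/2$ for prime $q$ in 1970. For general $q$, the best exponent known so far was $3/4$, due to B.~Kerr. We also treat shorter sums when the radical of $q$ is small, and sums with multiplicative coefficients.

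\vspace{0.5cm}

\textbf{\S 1. Introduction}

\vspace{0.3cm}

This paper concerns character sums over shifted primes,
\begin{equation}\label{eq1}
T(x)\,=\,\sum_{n\le x}\Lambda(n)\chi(n+a).
\end{equation}
Throughout, $q$ is a large integer, $\chi$ is a primitive Dirichlet character modulo $q$, $(a,q)=1$, and $\Lambda$ is the von Mangoldt function. We write $\rho=\rad(q)$ for the product of the distinct prime divisors of $q$ and $n^{*}$ for the inverse of $n$ modulo $q$. A prime on a summation sign restricts the variables to integers coprime to $q$.

The problem of estimating (\ref{eq1}) goes back to I.M.~Vinogradov, who obtained a non-trivial bound for prime $q$ and $x\ge q^{3/4+\vep}$ \cite{Vin}. In 1970, A.A.~Karatsuba \cite{Kar} proved such a bound for prime $q$ and
\begin{equation}\label{eq2}
x\,\ge\,q^{1/2+\vep}.
\end{equation}
For prime moduli this exponent has not been lowered since.

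For an arbitrary modulus, Z.Kh.~Rakhmonov \cite{Rak86} estimated $T(x)$ in the range $x\ge q^{1+\vep}$. His exponent was then reduced in three steps:
\[
x\ge q^{8/9+\vep},\qquad x\ge q^{5/6+\vep},\qquad x\ge q^{3/4+\vep}.
\]
These results belong, respectively, to J.B.~Friedlander, K.~Gong and I.E.~Shparlinski \cite{FGS}, to Rakhmonov \cite{Rak14}, and to B.~Kerr \cite{Kerr}. Karatsuba's range (\ref{eq2}) is known when $q$ is cube-free (see \cite{RM}, \cite{Rak17}). The cube-free condition comes from Burgess's method, which needs square-root cancellation in certain complete sums. Modulo $p^{3}$ and higher prime powers, such cancellation can fail.

We remove this condition and prove the bound in the range (\ref{eq2}) for every modulus. In theorems 1--5, $0<\vep<0.1$ is fixed. The number $\delta>0$ and the implied constants depend on $\vep$ alone.

\vspace{0.3cm}

\textsc{Theorem 1.} \emph{Let $q$ be arbitrary and let $q^{1/2+\vep}\le x\le q^{2}$. Then}
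\[
\sum_{n\le x}\Lambda(n)\chi(n+a)\,\ll\,xq^{-\delta}.
\]

When the radical of $q$ is small, one can go below $\sqrt{q}$.

\vspace{0.3cm}

\textsc{Theorem 2.} \emph{The estimate of theorem 1 also holds for $\rho^{2}q^{\vep}\le x\le q^{2}$.}

\vspace{0.3cm}

\textsc{Theorem 3.} \emph{Let $\min(\sqrt{q},\rho^{2})\,q^{\vep}\le x\le q^{2}$. Then}
\[
\prsum_{n\le x}\mu(n)\chi(n+a)\,\ll\,xq^{-\delta}.
\]

For prime $q$, sums with general multiplicative coefficients were estimated in \cite{GJ}, \cite{GJK}. For an arbitrary modulus we have the following.

\vspace{0.3cm}

\textsc{Theorem 4.} \emph{Let $\min(\sqrt{q},\rho)\,q^{\vep}\le x\le q^{2}$ and let $f$ be a multiplicative function with $|f(n)|\le 1$. Then, as $q\to\infty$, uniformly in $x,f,\chi$ and $a$,}
\[
\prsum_{n\le x}f(n)\chi(n+a)\,=\,o(x).
\]

All of these rest on one estimate for double sums.

\vspace{0.3cm}

\textsc{Theorem 5.} \emph{Let $M,N\ge q^{\vep}$ and $MN\le q^{2}$. Suppose that at least one of the conditions}
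\[
MN\ge q^{1/2+\vep},\qquad \max(M,N)\ge \rho q^{\vep}
\]
\emph{is satisfied. Then, for any $x$ and any complex numbers with $|\alpha_{m}|,|\beta_{n}|\le 1$,}
\begin{equation}\label{eq3}
W\,=\,\prsum_{M<m\le 2M}\;\prsum_{\substack{N<n\le 2N\\ mn\le x}}\alpha_{m}\beta_{n}\chi(mn+a)\,\ll\,MNq^{-\delta}.
\end{equation}

As in \cite{Kar}, Cauchy's inequality and the shift $n\mapsto n+uv$ of Burgess's method \cite{Bur} lead to very short sums
\[
\sum_{v\le V}\chi(X+v)\ochi(Y+v).
\]
The usual next step is to sum a high moment over all $X$ and $Y$. For $q=p^{e}$ with $e\ge2$, the elementary bound for each of the two complete sums is $p^{e-1}$. Their product $p^{2e-2}$ exceeds the required size $q$ as soon as $e\ge 3$.

Our new step, made in lemma 6, treats $X$ and $Y$ differently. We fix $Y$ modulo $p$, at a cost of $p$. Products of any number of the functions $v\mapsto\chi(Y+v)$ then form a set of size $q^{O(1)}$, where the exponent does not depend on the number of factors. After we raise the sum to a high power, these functions can therefore be removed at a negligible cost. Only the complete sum over $X$ remains, and the total is $p\cdot p^{e-1}=q$.

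\vspace{0.5cm}

\textbf{\S 2. Auxiliary assertions}

\vspace{0.3cm}

In \S\S\,2 and 3, $K\ge 3$ and $k\ge1$ are fixed integers. The implied constants and the terms $o(1)$ may depend on them. We write $e_{d}(t)=e^{2\pi it/d}$ and denote by $\omega(q)$ the number of prime divisors of $q$. We often use the standard facts that $C^{\omega(q)}\le q^{o(1)}$ for fixed $C$, and that a non-zero integer of size at most $q^{O(1)}$ has at most $q^{o(1)}$ divisors.

For a positive integer $d$ put $r(d)=\prod_{p^{e}\|d}p^{\lceil e/K\rceil}$. Then
\begin{equation}\label{eq4}
\rad(d)\mid r(d),\qquad r(d)\mid d,\qquad d\mid r(d)^{K},\qquad r(d)\le \rad(d)\,d^{1/K}.
\end{equation}
For a character $\psi$ modulo $d$ and an integer vector $\mathbf{v}=(v_{1},\ldots,v_{2k})$, let
\[
S(\psi;\mathbf{v})\,=\,\sum_{X=1}^{d}\;\prod_{i=1}^{k}\psi(X+v_{i})\overline{\psi}(X+v_{k+i}).
\]
We call a prime $p$ \emph{singular} for $\mathbf{v}$ if every coordinate of $\mathbf{v}$ is congruent modulo $p$ to some other coordinate. The first two lemmas are standard in Burgess's method.

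\vspace{0.3cm}

\textsc{Lemma 1.} \emph{Let $\psi$ be a primitive character modulo $p^{e}$, where $p$ is not singular for $\mathbf{v}$. Then}
\[
|S(\psi;\mathbf{v})|\le 2k\sqrt{p}\quad\text{if } e=1,\qquad |S(\psi;\mathbf{v})|\le 2kp^{e-1}\quad\text{if } e\ge 2.
\]

\textsc{Proof.} Let $e=1$ and let $s\ge 2$ be the order of $\psi$. Weil's theorem \cite[Theorem 11.23]{IK} states that $|\sum_{X \bmod p}\psi(F(X))|\le(\nu-1)\sqrt{p}$ if the monic polynomial $F$ has $\nu$ distinct roots and is not an $s$-th power. We apply it to $F(X)=\prod_{i\le k}(X+v_{i})(X+v_{k+i})^{s-1}$, which has a root of multiplicity $1$ or $s-1$.

Let $e\ge 2$. Since $\psi$ is primitive, $\psi(1+p^{e-1}t)=e_{p}(bt)$ with $p\nmid b$. Replacing $X$ by $X+p^{e-1}t$ multiplies a non-zero summand by $e_{p}(btR(X))$, where
\[
R(X)\,=\,\sum_{i=1}^{k}\Bigl(\frac{1}{X+v_{i}}-\frac{1}{X+v_{k+i}}\Bigr)\pmod p.
\]
After averaging over $t$, only the $X$ with $R(X)\equiv 0\pmod p$ survive. The function $R$ has a pole, because $p$ is not singular. So it has fewer than $2k$ zeros modulo $p$. $\Box$

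\vspace{0.3cm}

\textsc{Lemma 2.} \emph{Let $V\ge2$ be an integer and let $D(\mathbf{v})$ be the product of the primes $p\mid q$ that are singular for $\mathbf{v}$. Then $D(\mathbf{v})>V$ for at most $V^{3k/2}q^{o(1)}$ vectors $\mathbf{v}\in[1,V]^{2k}$.}

\vspace{0.3cm}

\textsc{Proof.} If $p$ is singular, the coordinates of $\mathbf{v}$ take at most $k$ values modulo $p$. Hence at most $k^{2k}V^{k}$ vectors have a singular prime $p>V$.

For any other vector with $D(\mathbf{v})>V$, the number $D(\mathbf{v})$ has a divisor $d$ with $\sqrt{V}<d\le V$. Indeed, either one of its prime factors lies in this range, or we can multiply prime factors not exceeding $\sqrt V$ until the product does. For a given $d\mid q$, the number of such vectors is at most
\[
k^{2k\omega(q)}d^{k}\,(2V/d)^{2k}\,\le\,V^{3k/2}q^{o(1)}.
\]
Summation over $d$ finishes the proof. $\Box$

\vspace{0.3cm}

Congruences of the next type also occur in \cite{Kar} and \cite{Rak17}.

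\vspace{0.3cm}

\textsc{Lemma 3.} \emph{Let $1\le M\le q$ and $1\le U\le N\le q^{2}$. Let $J$ be the number of solutions of}
\[
(n+am^{*})u^{*}\,\equiv\,(n_{1}+am_{1}^{*})u_{1}^{*}\pmod{q}
\]
\emph{in integers $M<m,m_{1}\le 2M$, $1\le n,n_{1}\le 2N$ and primes $U<u,u_{1}\le 2U$, with $(mm_{1}uu_{1},q)=1$. Then}
\[
J\,\le\,q^{o(1)}MNU\Bigl(1+\frac{M^{2}NU}{q\min(M,U)}\Bigr).
\]

\textsc{Proof.} The congruence is equivalent to
\[
mm_{1}w\equiv aA \pmod q,\qquad w=nu_{1}-n_{1}u,\quad A=mu-m_{1}u_{1}.
\]
Here $|w|\le 4NU$ and $|A|\le 4MU$.

Suppose first that $u=u_{1}$, so that $mm_{1}(n-n_{1})\equiv a(m-m_{1})\pmod q$. If $n=n_{1}$, then $m=m_{1}$, and there are $O(MNU)$ such solutions. Otherwise we fix $m-m_{1}$ in $O(M)$ ways. The non-zero integer $mm_{1}(n-n_{1})$ then takes $O(1+M^{2}N/q)$ values, and each value gives at most $q^{o(1)}$ triples $(m,m_{1},n-n_{1})$. Choosing $n$ and $u$, we get at most $q^{o(1)}MNU(1+M^{2}N/q)$ solutions.

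Now let $u\ne u_{1}$. Given $u,u_{1},w$, there are $O(N/U)$ pairs $n,n_{1}$. If $w=0$, then $m,u,u_{1}$ determine $m_{1}$, and again there are $O(MNU)$ solutions.

If $w\ne0$, fix $g=(m,m_{1})\le 2M$. Since $g\mid A$, there are $O(MU/g)$ values of $A$. For each of them, the non-zero integer $mm_{1}w/g^{2}$ lies in a fixed class modulo $q$. It therefore takes $O(1+M^{2}NU/(g^{2}q))$ values, and each gives at most $q^{o(1)}$ triples $(m,m_{1},w)$. Finally, the equation $mu-m_{1}u_{1}=A$ has at most $1+Ug/M$ solutions $u,u_{1}$. So the contribution of this case does not exceed
\begin{multline*}
q^{o(1)}\,\frac{N}{U}\sum_{g\le 2M}\Bigl(\frac{MU}{g}+U^{2}\Bigr)\Bigl(1+\frac{M^{2}NU}{g^{2}q}\Bigr)\\
\le\,q^{o(1)}MNU\Bigl(1+\Bigl(\frac1M+\frac1U\Bigr)\frac{M^{2}NU}{q}\Bigr).\quad\Box
\end{multline*}

The following lemma is needed when the variables are longer than $\rho$. It is a form of the $q$-analogue of van der Corput's method \cite{HB}. For related treatments of moduli with a small radical or small prime factors, see \cite{Iwa}, \cite{Chang}.

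\vspace{0.3cm}

\textsc{Lemma 4.} \emph{Let $q$ be large, $\rho\le q^{1-2/K}$ and $H=[q^{1/(2K^{3})}]$. Then there exist}

(a) \emph{an integer $1\le\ell<K$ and a divisor $d$ of $r(q)$;}

(b) \emph{a finite list $\mathcal{S}$, with repetitions allowed, of positive multiples of $\rho$ not exceeding $\rho q^{3/K}$;}

(c) \emph{a function $\Psi\colon\mathbb{Z}/d\mathbb{Z}\to[0,1]$ with $\sum_{g \bmod d}\Psi(g)\le Kd/H$,}

\noindent\emph{such that for all $X,Y$ coprime to $q$}
\begin{align*}
\Bigl|\frac{1}{|\mathcal S|}\sum_{s\in\mathcal{S}}\chi(X+s)\Bigr|^{2^{\ell}}&\le\,\Psi\bigl((X^{*})^{\ell}\bigr),\\
\Bigl|\frac{1}{|\mathcal S|}\sum_{s\in\mathcal{S}}\chi(X+s)\ochi(Y+s)\Bigr|^{2^{\ell}}&\le\,\Psi\bigl((X^{*})^{\ell}-(Y^{*})^{\ell}\bigr).
\end{align*}

\textsc{Proof.} Put $r=r(q)$ and $d_{i}=(q,r^{i})/(q,r^{i-1})$ for $1\le i\le K$. Every $d_{i}$ divides $r$. By (\ref{eq4}), $d_{1}=r$ and $d_{2}\cdots d_{K}=q/r\ge q^{1/K}$. So there is a largest index $\ell+1\ge 2$ with $d_{\ell+1}\ge q^{1/K^{2}}$. We set
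\[
d=d_{\ell+1},\qquad w=d_{\ell+2}\cdots d_{K}\le q^{1/K}.
\]
The number $u=r^{\ell}/(q,r^{\ell})$ is coprime to $q/(q,r^{\ell})=dw$. Hence
\[
r^{\ell}w\,=\,u\,q/d,\qquad (u,d)=1.
\]
Also $d\mid r$ and $r\mid q/d$, so $t\mapsto\chi(1+tq/d)$ is an additive character modulo $d$. Since $\chi$ is primitive, it equals $e_{d}(bt)$ with $(b,d)=1$.

Let $\mathcal{S}$ consist of the $H^{\ell}$ numbers
\[
s(\mathbf{h})=r(wh_{1}+h_{2}+\ldots+h_{\ell}),\qquad 1\le h_{i}\le H.
\]
Property (b) follows from (\ref{eq4}).

For variables $T,s_{1},\ldots,s_{\ell}$, consider the $2^{\ell}$ linear forms $T+\sum_{i\in I}s_{i}$, where $I\subseteq\{1,\ldots,\ell\}$. Let $A$ be the product of those with $\ell-|I|$ even, and let $C$ be the product of the others. We have $A=C$ whenever some $s_{i}$ vanishes. Hence
\[
A\,=\,C+s_{1}\cdots s_{\ell}\,F,\qquad F\in\mathbb{Z}[T,s_{1},\ldots,s_{\ell}].
\]
For real $T>0$ and small $s_{i}$, the quantity $\log(A/C)$ is the $\ell$-th mixed difference of $\log T$. Letting all $s_{i}\to0$, we find that
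\[
\frac{F}{C}\bigg|_{s_{1}=\ldots=s_{\ell}=0}\,=\,cT^{-\ell},\qquad c=(-1)^{\ell-1}(\ell-1)!.
\]

Now apply Cauchy's inequality once in each of the variables $h_{1},\ldots,h_{\ell}$. This gives
\[
\Bigl|H^{-\ell}\sum_{\mathbf{h}}\chi(X+s(\mathbf{h}))\Bigr|^{2^{\ell}}\,\le\,H^{-2\ell}\sum_{\mathbf{h},\mathbf{h}'}\chi(AC^{*}),
\]
where $A$ and $C$ are evaluated at
\[
T=X+s(\mathbf{h}'),\qquad s_{1}=rw(h_{1}-h_{1}'),\qquad s_{i}=r(h_{i}-h_{i}')\quad(i\ge2).
\]
All the linear forms are congruent to $X$ modulo $r$, so they are coprime to $q$. Write $\Pi=\prod_{i}(h_{i}-h_{i}')$. Since $s_{1}\cdots s_{\ell}=u\Pi q/d$ and $d\mid r$, we get
\[
AC^{*}\equiv 1+cu\Pi(X^{*})^{\ell}q/d\pmod q,\qquad \chi(AC^{*})=e_{d}\bigl(bcu\Pi(X^{*})^{\ell}\bigr).
\]
Thus the first inequality holds with
\[
\Psi(g)\,=\,H^{-2\ell}\sum_{\mathbf{h},\mathbf{h}'}e_{d}(bcu\Pi g).
\]
The same computation, made for $X$ and $Y$ together, proves the second one.

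The sum over $h_{\ell},h_{\ell}'$ is the square of an absolute value, so $0\le\Psi\le 1$. The mean of $\Psi$ is the proportion of pairs $\mathbf{h},\mathbf{h}'$ with $d\mid c\Pi$. Since $|c\Pi|\le K!\,H^{K}<d$, this happens only if $\Pi=0$. The proportion of such pairs is at most $\ell/H$. $\Box$

\vspace{0.3cm}

Below we put $\delta_{1}=2^{-K-1}K^{-3}$. For $\ell<K$ we then have $H^{-1/2^{\ell}}\ll q^{-2\delta_{1}}$. We shall also use that, for $t\mid q$, a congruence $Z^{\ell}\equiv g\pmod t$ has at most $2\ell^{\omega(q)}$ solutions coprime to $t$.

\vspace{0.3cm}

\textsc{Lemma 5.} \emph{Let $(m,q)=1$, $L\ge 1$ and $\Sigma=\prsum_{n\le L}\chi(mn+a)$. Then}
\[
\Sigma\,\ll\,q^{1/2+o(1)}+Lq^{-1}.
\]
\emph{If $\rho\le q^{1-2/K}$, then also}
\[
\Sigma\,\ll\,\rho q^{3/K}+Lq^{-\delta_{1}}.
\]

\textsc{Proof.} We have $\Sigma=\sum_{t\mid q}\mu(t)\sum_{n\le L/t}\chi(mtn+a)$. The term $t=q$ is at most $L/q$ in absolute value. For $t<q$, expand $\chi$ in additive characters by means of the Gauss sum. The inner sum is then
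\[
\ll\,q^{-1/2}\prsum_{b=1}^{q}\Bigl\|\frac{bm}{q/t}\Bigr\|^{-1}\,\ll\,\sqrt{q}\,\log q,
\]
where $\|\cdot\|$ is the distance to the nearest integer. This proves the first bound.

For the second, we use lemma 4. We may assume that $L\ge\rho q^{3/K}\ge d$. A shift of $n$ by $s\in\mathcal S$ preserves the condition $(n,q)=1$, so
\[
|\Sigma|\,\le\,\sum_{n\le L}\Bigl|\frac{1}{|\mathcal S|}\sum_{s\in\mathcal{S}}\chi(X+s)\Bigr|+O(\rho q^{3/K}),\qquad X=n+am^{*}.
\]
The terms with $(X,q)>1$ vanish. For the others, $(X^{*})^{\ell}$ takes each value modulo $d$ at most $q^{o(1)}L/d$ times. By lemma 4 and H\"older's inequality, the last sum over $n$ is at most $L(q^{o(1)}/H)^{1/2^{\ell}}\ll Lq^{-\delta_{1}}$. $\Box$

\vspace{0.5cm}

\textbf{\S 3. Proof of theorem 5}

\vspace{0.3cm}

We begin with the main lemma. In it the first coordinate is counted modulo $q$, but the second only modulo $\rho$.

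\vspace{0.3cm}

\textsc{Lemma 6.} \emph{Let $V=[q^{1/K}]$ and $\delta_{2}=1/(9K^{4})$. Let $\mathcal{B}$ be the set of pairs $(X,Y)$ of residues modulo $q$ such that}
\[
\Bigl|\sum_{v=1}^{V}\chi(X+v)\ochi(Y+v)\Bigr|\,\ge\,Vq^{-\delta_{2}}.
\]
\emph{As $(X,Y)$ runs through $\mathcal{B}$, the pair $(X \bmod q,\;Y \bmod \rho)$ takes at most $q^{1+4/K+o(1)}$ values.}

\vspace{0.3cm}

\textsc{Proof.} Write $q=q_{1}q_{2}$, where $q_{1}$ is the product of the primes that divide $q$ exactly once. Let $\chi=\chi_{1}\chi_{2}$ be the corresponding factorization. Put $\rho_{2}=\rad(q_{2})$ and $r=r(q_{2})$, so that $\rho=q_{1}\rho_{2}$ divides $q_{1}r$. We take
\[
j=K^{2},\qquad k=4K^{3},\qquad \Delta=q^{-j\delta_{2}}.
\]

Fix a residue $c$ modulo $r$. Among the pairs in $\mathcal{B}$ with $Y\equiv c\pmod r$, choose one for each value of $(X\bmod q,\;Y\bmod q_{1})$ that occurs. Let $\mathcal{Z}$ be the chosen set and let $Z=|\mathcal{Z}|$. There are $r\le\rho_{2}q^{1/K}$ residues $c$, so it is enough to show that
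\begin{equation}\label{eq5}
Z\,\le\,\rho_{2}^{-1}q^{1+3/K+o(1)}.
\end{equation}
We may assume that $Z\ge1$.

For suitable numbers $\theta_{z}$ with $|\theta_{z}|=1$, we have
\[
\sum_{v=1}^{V}\Bigl|\sum_{z=(X,Y)\in\mathcal{Z}}\theta_{z}\,\chi(X+v)\ochi(Y+v)\Bigr|\,\ge\,ZVq^{-\delta_{2}}.
\]
Raise this to the $j$-th power and apply H\"older's inequality. We obtain
\begin{equation}\label{eq6}
\sum_{v=1}^{V}\Bigl|\sum_{\mathbf{z}\in\mathcal{Z}^{j}}\theta_{\mathbf{z}}\,h_{\mathbf{z}}(v)\,\ochi_{2}\bigl(P_{\mathbf{z}}(v)\bigr)\Bigr|\,\ge\,Z^{j}V\Delta,
\end{equation}
where $|\theta_{\mathbf z}|=1$ and, for $\mathbf{z}=((X_{1},Y_{1}),\ldots,(X_{j},Y_{j}))$,
\[
h_{\mathbf{z}}(v)=\prod_{i=1}^{j}\chi(X_{i}+v)\ochi_{1}(Y_{i}+v),\qquad P_{\mathbf{z}}(T)=\prod_{i=1}^{j}(T+Y_{i}).
\]

Write $Y_{i}=c+rt_{i}$. Since $q_{2}\mid r^{K}$, we have
\[
P_{\mathbf{z}}(T)\,\equiv\,\sum_{\nu=0}^{K-1}r^{\nu}\sigma_{\nu}(t_{1},\ldots,t_{j})\,(T+c)^{j-\nu}\pmod{q_{2}},
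\]
where $\sigma_{\nu}$ are the elementary symmetric polynomials. So $P_{\mathbf{z}}$ takes at most $q^{K}$ values modulo $q_{2}$. The essential point is that this bound does not depend on $j$.

Split $\mathcal{Z}^{j}$ into classes $\mathcal{T}$ according to $P_{\mathbf{z}}\bmod q_{2}$. Within a class, the factor $\ochi_{2}(P_{\mathbf z}(v))$ depends only on $v$. Hence (\ref{eq6}) gives
\[
\sum_{\mathcal{T}}G(\mathcal{T})\,\ge\,Z^{j}V\Delta,\qquad G(\mathcal{T})=\sum_{v=1}^{V}\Bigl|\sum_{\mathbf{z}\in\mathcal{T}}\theta_{\mathbf{z}}h_{\mathbf{z}}(v)\Bigr|\,\le\,V|\mathcal{T}|.
\]
The classes with $|\mathcal{T}|<\frac12Z^{j}\Delta q^{-K}$ contribute less than $\frac12Z^{j}V\Delta$ to this sum. The same is true of the classes with $G(\mathcal{T})<\frac12|\mathcal{T}|V\Delta$. Therefore some class satisfies both
\begin{equation}\label{eq7}
|\mathcal{T}|\,\ge\,\tfrac12Z^{j}\Delta q^{-K}\qquad\text{and}\qquad G(\mathcal{T})\,\ge\,\tfrac12|\mathcal{T}|V\Delta.
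\end{equation}

For this class there are numbers $\gamma_{v}$ with $|\gamma_{v}|=1$, independent of $\mathbf{z}$, such that
\[
G(\mathcal{T})\,\le\,\sum_{\mathbf{z}\in\mathcal{T}}\Bigl|\sum_{v=1}^{V}\gamma_{v}h_{\mathbf{z}}(v)\Bigr|.
\]
The function $h_{\mathbf{z}}$ depends only on the residues $X_{i}\bmod q$ and $Y_{i}\bmod q_{1}$. By the choice of $\mathcal{Z}$, different $\mathbf{z}$ have different systems of such residues. We apply H\"older's inequality, extend the summation to all these systems and expand the $2k$-th power:
\begin{equation}\label{eq8}
|\mathcal{T}|\bigl(\tfrac12V\Delta\bigr)^{2k}\,\le\,\sum_{\mathbf{z}\in\mathcal{T}}\Bigl|\sum_{v=1}^{V}\gamma_{v}h_{\mathbf{z}}(v)\Bigr|^{2k}\,\le\sum_{\mathbf{v}\in[1,V]^{2k}}\bigl|S(\chi;\mathbf{v})S(\chi_{1};\mathbf{v})\bigr|^{j}.
\end{equation}

Both complete sums factor over the prime powers in their moduli. By lemma 1, a non-singular prime $p\mid q_{1}$ contributes at most $(2k)^{2}p$ to their product. A non-singular prime $p$ with $p^{e}\|q_{2}$ contributes at most $2kp^{e-1}$. For singular primes, the trivial bounds are $p^{2}$ and $p^{e}$ respectively. Thus
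\[
\bigl|S(\chi;\mathbf{v})S(\chi_{1};\mathbf{v})\bigr|\,\le\,(2k)^{2\omega(q)}\,\frac{q}{\rho_{2}}\,D(\mathbf{v}).
\]
Since $V^{k/2}\gg q^{2K^{2}}=q^{2j}$, lemma 2 yields
\[
\sum_{\mathbf{v}}D(\mathbf{v})^{j}\,\le\,V^{2k+j}+q^{j+o(1)}V^{3k/2}\,\ll\,V^{2k+j}.
\]
Combining these bounds with (\ref{eq7}) and (\ref{eq8}), we find that
\[
Z^{j}\,\le\,q^{K+o(1)}\Delta^{-2k-1}(qV/\rho_{2})^{j},
\qquad\text{that is,}\qquad
Z\,\le\,\rho_{2}^{-1}V\,q^{1+K/j+(2k+1)\delta_{2}+o(1)}.
\]
Here $V\le q^{1/K}$, $K/j=1/K$ and $(2k+1)\delta_{2}\le 1/K$. This proves (\ref{eq5}). $\Box$

\vspace{0.3cm}

\textsc{Proof of Theorem 5.} Take $K=\lceil 20/\vep\rceil$. By symmetry we may assume that $M\le N$, and then $M\le q$. Apply Cauchy's inequality in $n$ and drop the condition $(n,q)=1$ by positivity. This gives
\[
|W|^{2}\,\le\,2N\,\Omega,\qquad \Omega\,=\prsum_{M<m_{1},m_{2}\le 2M}\Bigl|\sum_{n\in I}\chi(n+am_{1}^{*})\ochi(n+am_{2}^{*})\Bigr|,
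\]
where $I\subseteq(N,2N]$ is an interval depending on $m_{1},m_{2}$. We have to show that $\Omega\ll M^{2}Nq^{-\delta}$ for some $\delta=\delta(\vep)>0$.

At least one of the following holds:
\begin{align*}
&\text{(A)}\quad MN\ge q^{1/2+\vep}\quad\text{and}\quad M\le\rho q^{\vep/2};\\
&\text{(B)}\quad N\ge\rho q^{\vep/2}\quad\text{and}\quad\rho\le q^{1-\vep/2}.
\end{align*}
Indeed, if $M>\rho q^{\vep/2}$, then (B) follows from $M\le\min(N,q)$. If $MN<q^{1/2+\vep}$, then $\rho q^{\vep}\le N<\sqrt q$ by the hypotheses, and (B) holds again.

\vspace{0.2cm}

\emph{Case} (A). Let $V=[q^{1/K}]$ and $U=Nq^{-2/K}$. Since $N\ge q^{1/4+\vep/2}$, we have $U\ge q^{1/4}$. Let $\mathcal{U}$ be the set of primes $U<u\le 2U$ not dividing $q$. Then $|\mathcal{U}|\gg U/\log q$.

Replace $n$ by $n+uv$ and average over $u\in\mathcal{U}$ and $1\le v\le V$. We get
\[
\Omega\,\le\,\frac{1}{|\mathcal{U}|V}\prsum_{m_{1},m_{2}}\;\sum_{N<n\le 2N}\;\sum_{u\in\mathcal{U}}\Bigl|\sum_{v=1}^{V}\chi(X+v)\ochi(Y+v)\Bigr|+O\bigl(M^{2}Nq^{-1/K}\bigr),
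\]
where
\[
X\equiv(n+am_{1}^{*})u^{*},\qquad Y\equiv(n+am_{2}^{*})u^{*}\pmod q.
\]
Let $R$ be the number of quadruples $(m_{1},m_{2},n,u)$ for which $(X,Y)\in\mathcal{B}$. Then
\begin{equation}\label{eq9}
\Omega\,\ll\,M^{2}N\Bigl(q^{-\delta_{2}}+\frac{R\log q}{M^{2}NU}\Bigr).
\end{equation}

Let $J_{1}$ be the number of pairs of quadruples with $X\equiv X'\pmod q$ and $Y\equiv Y'\pmod\rho$. By lemma 6 and Cauchy's inequality,
\[
R^{2}\,\le\,q^{1+4/K+o(1)}J_{1}.
\]
The first congruence involves neither $m_{2}$ nor $m_{2}'$, and it has at most $J$ solutions, with $J$ as in lemma 3. Given such a solution and $m_{2}$, the second congruence determines $m_{2}'$ modulo $\rho$. Hence
\[
J_{1}\,\ll\,JM(1+M/\rho)\,\ll\,JMq^{\vep/2}.
\]
Now $M^{2}NU\ge q^{1+2\vep-2/K}\ge q^{1+\vep}$ and $\min(M,U)\ge q^{\vep}$. So lemma 3 gives
\[
\Bigl(\frac{R}{M^{2}NU}\Bigr)^{2}\,\le\,q^{4/K+\vep/2+o(1)}\Bigl(\frac{q}{M^{2}NU}+\frac{1}{\min(M,U)}\Bigr)\,\ll\,q^{-\vep/4}.
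\]
In view of (\ref{eq9}), we conclude that $\Omega\ll M^{2}Nq^{-\delta_{2}}$.

\vspace{0.2cm}

\emph{Case} (B). Here lemma 4 applies, and $\rho q^{3/K}\le Nq^{-\vep/4}$. There are at most $q^{o(1)}M^{2}H^{-1/2}$ pairs with $(m_{1}-m_{2},q)>\sqrt{H}$, and we estimate their contribution trivially. For the other pairs, we shift $n$ by $s\in\mathcal{S}$ and average. This gives
\begin{equation}\label{eq10}
\Omega\,\ll\,\sum_{(m_{1},m_{2},n)\in\mathcal{N}}\Psi\bigl((X^{*})^{\ell}-(Y^{*})^{\ell}\bigr)^{1/2^{\ell}}+M^{2}N\bigl(q^{o(1)}H^{-1/2}+q^{-\vep/4}\bigr),
\end{equation}
where now $X=n+am_{1}^{*}$ and $Y=n+am_{2}^{*}$. The set $\mathcal{N}$ consists of the triples with $M<m_{1},m_{2}\le2M$, $N<n\le 2N$, $(m_{1}m_{2}XY,q)=1$ and $(m_{1}-m_{2},q)\le\sqrt H$.

For a given $g$, we count the triples in $\mathcal{N}$ with
\begin{equation}\label{eq11}
(X^{*})^{\ell}-(Y^{*})^{\ell}\,\equiv\,g\pmod d.
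\end{equation}
Write $d=d'd''$, where $d'$ is the product of the primes that divide $d$ exactly once. If $p^{e}\|q$ and $p\mid d''$, then $e>K$ and $\lceil e/K\rceil\le 2e/K$. Hence $d''\le q^{2/K}\le M$. Also $d\le r(q)\le N$.

Fix $m_{2}$ and the residue of $n$ modulo $d''$, in $O(Md'')$ ways. Then (\ref{eq11}) leaves at most $q^{o(1)}$ values for $X$ modulo $d''$, and so at most $q^{o(1)}M/d''$ values for $m_{1}$. Fix one of them.

Let $p\mid d'$ and $p\nmid m_{1}-m_{2}$. Modulo $p$, the polynomial $Y^{\ell}-X^{\ell}-gX^{\ell}Y^{\ell}$ in the variable $n$ has degree at most $2\ell$. It is not identically zero, since it does not vanish at $n=-am_{1}^{*}$. Hence $n$ lies in at most $(2\ell)^{\omega(q)}\sqrt{H}$ classes modulo $d'$. Each class modulo $d$ contains $O(N/d)$ values of $n$.

Thus (\ref{eq11}) has at most $q^{o(1)}M^{2}N\sqrt{H}/d$ solutions. By property (c) of lemma 4,
\[
\sum_{(m_{1},m_{2},n)\in\mathcal{N}}\Psi\bigl((X^{*})^{\ell}-(Y^{*})^{\ell}\bigr)\,\le\,q^{o(1)}M^{2}NH^{-1/2}.
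\]
H\"older's inequality and (\ref{eq10}) now give $\Omega\ll M^{2}Nq^{-\delta_{1}/2}$. This completes the proof. $\Box$

\vspace{0.5cm}

\textbf{\S 4. Proofs of theorems 1--4}

\vspace{0.3cm}

\textsc{Proof of Theorems 1--3.} Put $Q=\min(\sqrt q,\rho^{2})$. In all three theorems we have $Qq^{\vep}\le x\le q^{2}$. The terms of $T(x)$ with $(n,q)>1$ contribute $O(\log^{2}q)$, so we may omit them.

Let $y=q^{\vep/8}$. For an arithmetic function $F$, denote by $F_{0}$ and $F_{1}$ its restrictions to $n\le y$ and to $n>y$. Vaughan's identities (see \cite[\S 13.4]{IK}) can be written as
\begin{align*}
\Lambda\,&=\,\Lambda_{0}+\mu_{0}*\log-\mu_{0}*\Lambda_{0}*1+\mu_{1}*(\Lambda_{1}*1),\\
\mu\,&=\,2\mu_{0}-\mu_{0}*\mu_{0}*1+\mu_{1}*(\mu_{1}*1).
\end{align*}
Multiply them by $\chi(n+a)$ and sum over $n\le x$ coprime to $q$. Remove the logarithm by partial summation, and split the last term into dyadic ranges. Each of the sums in question is then at most
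\[
q^{o(1)}\bigl(y+\Sigma_{1}+\Sigma_{2}\bigr),\qquad \Sigma_{1}=\prsum_{m\le y^{2}}\;\max_{L\le x/m}\Bigl|\prsum_{n\le L}\chi(mn+a)\Bigr|.
\]
Here $\Sigma_{2}$ is the supremum of $|W|$ over the sums (\ref{eq3}) with $M,N\ge y$ and $MN\le x$.

If $Q=\sqrt q$, the first bound of lemma 5 gives
\[
\Sigma_{1}\,\ll\,q^{1/2+\vep/4+o(1)}+xq^{-1}\log q\,\ll\,xq^{-\vep/2}.
\]
If $Q=\rho^{2}$, then $\rho\le q^{1/4}$. The second bound of lemma 5, with $K=\lceil 20/\vep\rceil$, gives
\[
\Sigma_{1}\,\ll\,\rho q^{\vep/4+3/K}+xq^{-\delta_{1}}\log q\,\ll\,xq^{-\delta_{1}/2}.
\]

In $\Sigma_{2}$, the sums with $MN\le xq^{-\vep/4}$ are trivially $O(xq^{-\vep/4})$. For the others $MN\ge Qq^{3\vep/4}$. Hence either $MN\ge q^{1/2+\vep/8}$ or $\max(M,N)\ge\rho q^{\vep/8}$. Theorem 5, with $\vep/8$ in place of $\vep$, gives a power saving for each of them. Theorems 1--3 follow. $\Box$

\vspace{0.3cm}

\textsc{Proof of Theorem 4.} We pass to double sums by extracting a prime factor from a chosen interval. This device goes back to H.~Daboussi and I.~K\'atai \cite{Kat}. Versions of it were applied to character sums in \cite{GJ}, \cite{GJK} and to Kloosterman sums in \cite{Kor}.

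Fix $0<\eta<\vep/4$ and let $\nu(n)$ be the number of prime divisors of $n$ in the interval $\mathcal{I}=(q^{\eta},q^{\vep/2}]$. By Mertens' theorem and the Tur\'an--Kubilius inequality,
\[
\mathcal{L}=\sum_{p\in\mathcal{I}}\frac1p=\log\frac{\vep}{2\eta}+o(1),\qquad \sum_{n\le x}(\nu(n)-\mathcal{L})^{2}\ll x\mathcal{L},
\]
with an absolute implied constant. Let $S$ be the sum in theorem 4. Since $f(pn)=f(p)f(n)$ for $p\nmid n$, we obtain
\[
\mathcal{L}S\,=\,\prsum_{p\in\mathcal{I}}\;\prsum_{n\le x/p}f(p)f(n)\chi(pn+a)+O\bigl(x\sqrt{\mathcal{L}}+xq^{-\eta}\bigr).
\]

Split the double sum into $O(\log^{2}q)$ sums of the form (\ref{eq3}), with $q^{\eta}\le M\le q^{\vep/2}$ and $MN\le x$. Those with $MN\le xq^{-\eta}$ are trivially $O(xq^{-\eta})$. For the others,
\[
N\,\ge\,xq^{-\eta-\vep/2}\,\ge\,\min(\sqrt q,\rho)\,q^{\eta},
\]
so theorem 5 applies with $\eta$ in place of $\vep$. Hence the double sum is $o(x)$, and
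\[
|S|\,\ll\,x\Bigl(\log\frac{\vep}{2\eta}\Bigr)^{-1/2}+o(x).
\]
Since $\eta$ can be taken arbitrarily small, the theorem follows. $\Box$

\vspace{0.3cm}

We end with two comments on the limits of the method. First, we have not tried to optimize $\delta$. Case (A) saves $q^{c\vep^{4}}$, while the repeated differencing in case (B) gives only $\delta=e^{-C/\vep}$, where $c,C>0$ are absolute constants.

Second, the exponent $1$ in lemma 6 cannot be lowered, as the pairs with $X=Y$ show. This is the source of the condition $MN>\sqrt{q}$. For prime $q$, the problem of estimating $T(x)$ with $x<\sqrt{q}$ remains open.

\renewcommand{\refname}{\normalsize{Bibliography}}
\end{document}
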